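\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb}
\newcommand\RR{{\mathbb R}}
\newcommand\CC{{\mathbb C}}
\newcommand\NN{{\mathbb N}}
\newcommand\ZZ{{\mathbb Z}}
\newcommand\DD{{\mathbb D}}
\newcommand\GG{{\mathcal G}}
\newcommand\cN{{\mathcal N}}
\newcommand\cT{{\mathcal T}}
\newcommand\bF{{\mathbf F}}
\newcommand\hd{{\mathbf h}^d}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newenvironment{prf}[1][Proof]{\par\medskip\noindent{\bf #1.}}{\hfill$\Box$\par\medskip}

\begin{document}

\title[Irregular Gabor systems of Hermite functions]{Critical densities for irregular Gabor systems of Hermite functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the Beurling density above which every separated subset of the time-frequency plane generates a Gabor frame of Hermite functions. It equals $4d+1$, both for the vector-valued window $(h_0,\ldots,h_d)$ and for the single window $h_d$. For Riesz sequences with the vector-valued window, the critical density equals $(4d+7)/9$ if $d\equiv 2 \pmod 3$, and exceeds this number by at most $2/9$ otherwise. The proofs rest on a Jensen inequality for polyanalytic functions, which we derive from a recent bound for the number of zeros of polyanalytic polynomials.
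\end{abstract}

\maketitle

\section{Introduction and main results}

This paper establishes density theorems for Gabor systems of Hermite functions, without any lattice assumption. For $\mathbf f\in {\rm L}^2(\RR;\CC^{d+1})$ and $\gamma=(x,\xi)\in\RR^2$ we write
\[
\mathbf f_\gamma(t)=e^{2\pi i\xi(t-x)}\,\mathbf f(t-x),
\]
and to $\Gamma\subset\RR^2$ we associate the Gabor system $\GG(\mathbf f,\Gamma)=(\mathbf f_\gamma)_{\gamma\in\Gamma}$. It is a {\em frame} if $\sum_\gamma|\langle\mathbf g,\mathbf f_\gamma\rangle|^2\asymp\|\mathbf g\|^2$ for all $\mathbf g$, and a {\em Riesz sequence} if $\|\sum_\gamma c_\gamma\mathbf f_\gamma\|^2\asymp\sum_\gamma|c_\gamma|^2$ for all finitely supported $c$. Our windows are the Hermite functions and the vectors formed from them,
\[
h_k(t)=\frac{(-1)^k}{\sqrt{2^kk!\sqrt\pi}}\,e^{t^2/2}\frac{d^k}{dt^k}e^{-t^2},\qquad \hd=(h_0,\ldots,h_d).
\]
A set is {\em separated} if its points have mutual distances at least $\delta$ for some $\delta>0$, and {\em periodic} if it is a finite union of cosets of a lattice. The lower Beurling density of $\Gamma$ is
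\[
D^-(\Gamma)=\liminf_{r\to\infty}\ \inf_{y\in\RR^2}\frac{\#\{\gamma\in\Gamma:|\gamma-y|<r\}}{\pi r^2},
\]
and the upper density $D^+(\Gamma)$ is defined with $\limsup$ and $\sup$.

For the Gaussian $h_0$, density decides everything. By the work of Lyubarskii, Seip and Wallst\'en \cite{Ly,Se,SW}, a separated set generates a frame if and only if $D^-(\Gamma)>1$, and a Riesz sequence if and only if $D^+(\Gamma)<1$.

For $d\ge1$, most of the literature concerns lattices. F\"uhr \cite{Fu} proved that lattices with mesh size below a constant multiple of $(2d+1)^{-1/2}$ generate frames with window $\hd$. Gr\"ochenig and Lyubarskii \cite{GL} showed that a lattice does so if and only if its density exceeds $d+1$, and Abreu \cite{Ab} found the same threshold for Riesz sequences. Recent progress on lattices and the single window $h_d$ can be found in \cite{FP,FSZ,Le}.

The problem of passing to irregular sets is raised at the end of \cite{Fu}. Faulhuber \cite{Fa} showed that density greater than $d+1$ no longer guarantees a frame; see \cite{UZ} for further periodic counterexamples. Sets with sufficiently small holes generate frames for general reasons, but a set of large density may have arbitrarily large holes. We have not found a sufficient condition in terms of $D^-(\Gamma)$ alone in the literature, for any $d\ge1$. Our first result gives the optimal one.

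\begin{thm}\label{thm:frame}
Let $d\in\NN_0$.
\begin{enumerate}
\item[(a)] If $\Gamma\subset\RR^2$ is separated and $D^-(\Gamma)>4d+1$, then $\GG(\hd,\Gamma)$ is a frame of ${\rm L}^2(\RR;\CC^{d+1})$. In particular, $\GG(g,\Gamma)$ is a frame of ${\rm L}^2(\RR)$ for every nonzero $g\in{\rm span}(h_0,\ldots,h_d)$.
\item[(b)] For every $\epsilon>0$ there is a periodic set $\Gamma$ of density greater than $4d+1-\epsilon$ such that $\GG(h_d,\Gamma)$ is incomplete in ${\rm L}^2(\RR)$.
\end{enumerate}
\end{thm}

Thus $h_d$ and $\hd$ have the same critical density $4d+1$, although the second system has to span $d+1$ copies of ${\rm L}^2(\RR)$. For Riesz sequences, the threshold moves away from the lattice value $d+1$ in the opposite direction.

\begin{thm}\label{thm:riesz}
Let $d\in\NN_0$.
\begin{enumerate}
\item[(a)] If $\Gamma\subset\RR^2$ is separated and $D^+(\Gamma)<\frac{4d+7}9$, then $\GG(\hd,\Gamma)$ is a Riesz sequence.
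\item[(b)] For every $\epsilon>0$ there are a periodic set $\Gamma$ of density less than $\frac13\left\lceil\frac{4d+7}3\right\rceil+\epsilon$ and a nonzero $c\in\ell^1(\Gamma)$ such that $\sum_{\gamma}c_\gamma\hd_\gamma=0$.
\end{enumerate}
\end{thm}

The two constants agree for $d\equiv2\pmod 3$, and they never differ by more than $2/9$. The proof also gives the exact thresholds for $d=0,1,2,3$, namely $1$, $5/4$, $5/3$ and $9/4$; see Remark \ref{rem:small}.

\section{Method of proof: Gabor systems vs.\ zero sets}

We first translate to the Fock space $\mathcal F$ of entire functions with $\|G\|^2=\frac1\pi\int|G|^2e^{-|z|^2}dA<\infty$; see \cite{Gr} for background. The Bargmann transform $\mathcal B:{\rm L}^2(\RR)\to\mathcal F$ is unitary and maps $h_k$ to $e_k=z^k/\sqrt{k!}$. Up to a unimodular factor, it turns the time-frequency shift by $\gamma=(x,\xi)$ into
\[
W(\lambda)G(z)=e^{\bar\lambda z-|\lambda|^2/2}G(z-\lambda),\qquad\lambda=(x-2\pi i\xi)/\sqrt2 .
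\]
Throughout, $\Lambda\subset\CC$ is the image of $\Gamma$ under $\gamma\mapsto\lambda$. We write $\DD(a,r)$ for open discs, and $\DD_r=\DD(0,r)$. The map $\gamma\mapsto\lambda$ multiplies areas by $\pi$, and Beurling densities may be computed with ellipses in place of discs \cite{La}. Hence $D^\mp(\Gamma)$ are the limits of the infimum and the supremum over $a$ of $\#(\Lambda\cap\DD(a,r))/r^2$.

With $\nabla=\partial_z-\bar z$, Taylor expansion of $W(-z)G$ gives
\begin{equation}\label{eq:coef}
\langle G,W(z)e_k\rangle=(k!)^{-1/2}e^{-|z|^2/2}\,\nabla^kG(z).
\end{equation}
For $\mathbf f=(f_0,\ldots,f_d)$ put $F=\sum_k(k!)^{-1/2}\nabla^k\mathcal Bf_k$. By (\ref{eq:coef}) and the orthogonality relations,
\begin{equation}\label{eq:dict}
|\langle\mathbf f,\hd_\gamma\rangle|=|F(\lambda)|e^{-|\lambda|^2/2},\qquad\|\mathbf f\|^2=\frac1\pi\int_\CC|F|^2e^{-|z|^2}dA .
\end{equation}
The function $F$ is {\em polyanalytic}: it satisfies $\bar\partial^{d+1}F=0$, or equivalently $F=\sum_{k=0}^dF_k(z)\bar z^k$ with entire $F_k$.

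Beurling's method of weak limits \cite{Be} reduces frame estimates to a bound on the density of the zeros of $F$. For $d=0$ this bound is Jensen's formula. For $d\ge1$ the argument principle only counts zeros with signs, and $F$ may vanish on curves. Our substitute starts from the following theorem of Lundberg, Rosen and Zhang. It relies on the Thom conjecture, proved in \cite{KM}; the case $d=1$ is due to Khavinson and Neumann \cite{KN}.

\begin{thm}[{\cite[Theorem 1.1]{LRZ}}]\label{thm:lrz}
Let $N>d\ge1$, and let $P\in\CC[z,w]$ have degree $N$ in $z$ and degree $d$ in $w$. If $P(z,\bar z)$ has finitely many zeros, then it has at most $(4d+1)N-5d$.
\end{thm}

For a discrete set $\Lambda$ and a vector $\bF=(F_0,\ldots,F_d)\not\equiv0$ of entire functions, let
\[
n_\Lambda(r)=\#(\Lambda\cap\DD_r),\quad \cN_\Lambda(r)=\int_1^r\frac{n_\Lambda(t)}t\,dt,\quad \cT_\bF(r)=\frac1{2\pi}\int_0^{2\pi}\log|\bF(re^{i\theta})|\,d\theta ,
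\]
where $|\bF|$ is the euclidean norm.

\begin{thm}\label{thm:jensen}
Assume that $\cT_\bF(r)=O(r^2)$, and that $\sum_{k=0}^dF_k(z)\bar z^k$ vanishes on a separated set $\Lambda$. Then
\[
\cN_\Lambda(r)\le(4d+1)\,\cT_\bF(r)+o(r^2)\qquad(r\to\infty).
\]
\end{thm}

The difficulty in deriving this from Theorem \ref{thm:lrz} is that approximation by polynomials can destroy zeros. We therefore count approximate zeros in Section \ref{sec:approx}, and prove Theorem \ref{thm:jensen} in Section \ref{sec:jensen}. Theorem \ref{thm:frame}(a) then follows quickly. For Theorem \ref{thm:riesz}(a), we show that a linear relation on a sparse set is supported on the zeros of a polyanalytic function of small degree and growth.

Both sharpness proofs start from functions $A(|z|^2)+z^NB(|z|^2)$ with polynomials $A,B$, whose zeros lie on concentric circles. Such functions appear in \cite[Section 4]{LRZ}, and for $d=1$ in Rhie's gravitational lens \cite{Rh}. For frames we realize them with the single window $h_d$, and place copies along a disc packing. For Riesz sequences we use Abel's theorem to obtain a linear relation on their zeros that persists under perturbation.

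\section{Approximate zeros of polyanalytic polynomials}\label{sec:approx}

Let $N>d\ge1$, and let $P\ne0$ have degree at most $N$ in $z$ and at most $d$ in $w$. Let $C\subset\CC^2$ be its zero set and $X\to C$ the normalization. This is a proper map from a possibly disconnected Riemann surface. We regard $z,w$ as holomorphic functions on $X$, and write $|dz|^2=\frac i2dz\wedge d\bar z$. The area form of $C$ is $|dz|^2+|dw|^2$, and the harmonic map
\[
\phi=w-\bar z:X\to\CC
\]
has Jacobian $J=|dw|^2-|dz|^2$.

\begin{lemma}\label{lem:jac}
Let $0<\epsilon<\tau$.
\begin{enumerate}
\item[(a)] $\int_{\{|\phi|<\tau\}}|J|\le(4d+1)N\pi\tau^2$.
\item[(b)] If a relatively compact component $U$ of $\{|\phi|<\tau\}$ contains a point $p_0$ with $|\phi(p_0)|\le\epsilon$, then $\int_U|J|\ge\pi(\tau-\epsilon)^2$.
\end{enumerate}
\end{lemma}

\begin{prf}
(a) A polynomial in $z,\bar z$ of degrees at most $N,d$ has at most $(4d+1)N$ zeros with nonvanishing Jacobian. Indeed, finitely many such zeros survive small perturbations. We may therefore make the degrees exactly $N,d$ and subtract a small regular value. The zero set is then discrete and semialgebraic, hence finite, and Theorem \ref{thm:lrz} applies.

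We may take $P$ square-free. By Sard's theorem, almost every $t\in\CC$ is a regular value of $\phi$ that is not attained over a singular point of $C$. For such $t$, the points of $\phi^{-1}(t)$ give distinct zeros of $P(z,\bar z+t)$ with nonvanishing Jacobian. Thus $\#\phi^{-1}(t)\le(4d+1)N$, and the area formula gives (a).

(b) Let $\psi=\phi-\phi(p_0)$, $0<t<\tau-\epsilon$ and $\theta\in\RR$. The set
\[
K=\{p\in\overline U:e^{-i\theta}\psi(p)\in[-t,t]\}
\]
is a compact subset of $U$ containing $p_0$. The holomorphic function $H=e^{-i\theta}(w-\phi(p_0))+e^{i\theta}z$ has the same imaginary part as $e^{-i\theta}\psi$. It is nonconstant on $U$, except for at most one value of $e^{2i\theta}$, which we discard. Since $H$ is open, the real function $H|_K$ has no local extremum at a point where $|\psi|<t$. Its maximum and minimum are therefore attained at two distinct points where $\psi=\pm te^{i\theta}$. So for almost every $y\in\DD_{\tau-\epsilon}$, the values $y$ and $-y$ have together at least two preimages in $U$. The area formula gives (b).
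\end{prf}

A local version of this pairing of opposite perturbations is used in \cite[Section 3]{LRZ}. The main task in the next proof is to control the components that are not small.

\begin{prop}\label{prop:approx}
Fix $d\ge1$ and $\delta>0$. For all large $R\in\NN$, let $P_R\neq0$ have degree at most $N_R$ in $z$ and at most $d$ in $w$, where $d<N_R=O(R^2)$. Let $\Lambda_R\subset\DD_R$ be $\delta$-separated. Assume that for every $\lambda\in\Lambda_R$ there is $w$ with $P_R(\lambda,w)=0$ and $|w-\bar\lambda|\le1/R$. Then
\[
\#\Lambda_R\le(4d+1)N_R+o(R^2).
\]
\end{prop}

\begin{prf}
Define $C_R$ and $X_R$ as above, and let $\tau=R^{-1/2}$. For $\lambda\in\Lambda_R$ choose $p_\lambda\in X_R$ with $z(p_\lambda)=\lambda$ and $|\phi(p_\lambda)|\le1/R$. Let $U_\lambda$ be its component in $\{|\phi|<\tau\}$. Call $\lambda$ {\em short} if $z(U_\lambda)\subset\DD(\lambda,\delta/3)$, and {\em long} otherwise. The components of short points are distinct and relatively compact. By Lemma \ref{lem:jac}, there are at most $(4d+1)N_R(1-R^{-1/2})^{-2}$ of them.

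It remains to show that the number of long points is $o(R^2)$. Suppose that it is at least $\eta R^2$ along a subsequence, with $\eta>0$. Fix $L\ge\delta$.

{\em Step 1: Localization.} Let $\ell(a)$ be the number of long points in $\DD(a,L)$, and let $\mu(a)$ be the area of $C_R$ in $\DD(a,4L)\times\DD(\bar a,4L)$. For $R>4L$ we have $\int_{\DD_{2R}}\ell\,dA\ge\pi\eta L^2R^2$. The area form of $C_R$ is at most $2|dz|^2+|J|$, and almost every value of $z$ is taken at most $d$ times. Hence Fubini's theorem and Lemma \ref{lem:jac}(a) give
\[
\int_{\DD_{2R}}\mu\,dA\le16\pi L^2\int_{\{|z|<3R,\ |\phi|<8L\}}\big(2|dz|^2+|J|\big)\le KR^2,
\]
with $K$ independent of $R$. Comparing integrals, we find $a=a_R$ with
\[
\ell(a)\ge\frac{\eta L^2}{16}+\frac{\pi\eta L^2}{2K}\,\mu(a).
\]
By separation, $\ell(a)$ is bounded independently of $R$, and hence so is $\mu(a)$. After a translation by $(-a,-\bar a)$, which preserves $\phi$, we may assume $a=0$.

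{\em Step 2: A limit curve.} Let $\Omega=\DD_{4L}\times\DD_{4L}$. The curves $C_R\cap\Omega$ have bounded area. By Bishop's compactness theorem (\cite{Bi}, \cite[\S15.5]{Ch}), a subsequence converges locally in the Hausdorff sense to an analytic set $C_\infty\subset\Omega$ of pure dimension one. We may also assume that the long points in $\DD_L$ converge to $\delta$-separated points $\lambda_1,\ldots,\lambda_\ell$, with $\ell\ge\eta L^2/16$.

Each long point $\lambda$ gives a path in $U_\lambda$ from $p_\lambda$ to $\{|z-\lambda|=\delta/3\}$. Passing to limits of these paths, we see that $(\lambda_i,\bar\lambda_i)$ lies in a nontrivial continuum in $C_\infty\cap\{w=\bar z\}$. So some irreducible component $Y_i$ of $C_\infty$ meets $\{w=\bar z\}$ in a set accumulating at $(\lambda_i,\bar\lambda_i)$. The reflection $(z,w)\mapsto(\bar w,\bar z)$ of $\Omega$ fixes this set pointwise. By the identity theorem it maps $Y_i$ onto itself. Thus $Y=\bigcup_iY_i$ is invariant under the reflection.

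For all but countably many $z_0$, the fibre of $C_\infty$ over $z_0$ is discrete. We claim that it then has at most $d$ points. Otherwise, surround $d+1$ of its points by disjoint small circles in the $w$-plane that avoid the fibre. For $z$ near $z_0$ and large $R$, the polynomial $P_R(z,\cdot)$ has no zeros on these circles. Its number of zeros inside each circle is then independent of $z$, and it is positive because $C_R\to C_\infty$. This contradicts $\deg_wP_R\le d$.

It follows that $\int_Y|dz|^2\le16\pi dL^2$. By symmetry the same holds for $|dw|^2$, so
\begin{equation}\label{eq:area}
{\rm area}(Y)\le32\pi dL^2 .
\end{equation}

{\em Step 3: Counting the $\lambda_i$.} We use an estimate of Chern--Levine--Nirenberg type. Let $v=(|\phi|^2+\delta^2)^{1/2}$, and let $\Delta$ be the Laplacian of the induced metric on the normalization of $Y$. The Hessian of $y\mapsto(|y|^2+\delta^2)^{1/2}$ on $\RR^2$ is at least $\delta^2(|y|^2+\delta^2)^{-3/2}$. Moreover $\phi$ is harmonic, and its differential has squared norm $2$. Thus $\Delta v\ge2\delta^2v^{-3}$, which exceeds $1/(2\delta)$ where $|\phi|\le\delta$.

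Choose $0\le\chi\in C_c^\infty(\Omega)$, equal to $1$ on $\DD_{2L}\times\DD_{2L}$, with second derivatives $O(L^{-2})$. As $Y$ is a complex curve, $|\Delta\chi|=O(L^{-2})$ with an absolute constant. The balls of radius $\delta/2$ about the points $(\lambda_i,\bar\lambda_i)$ are disjoint. By Lelong's inequality \cite[\S15]{Ch}, each meets $Y$ in area at least $\pi\delta^2/4$. Green's formula and (\ref{eq:area}) now give
\[
\frac{\eta L^2}{16}\cdot\frac{\pi\delta}8\le\int_Y\chi\,\Delta v=\int_Yv\,\Delta\chi\le K_0\,dL,
\]
with an absolute constant $K_0$. For large $L$ this is false.
\end{prf}

\section{Proof of Theorem \ref{thm:jensen}}\label{sec:jensen}

For $d=0$ the theorem is Jensen's formula, so let $d\ge1$. For a unit vector $b\in\CC^{d+1}$ let $G_b=\sum b_kF_k$. If $\bF(z)\neq0$, the mean of $|\bF(z)|/|G_b(z)|$ over $b$ equals the mean of $1/|b_0|$, which is finite. Integrating over the circles $|z|=R$ and summing with weights $R^{-2}$, we find $G=G_b\not\equiv0$ with
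\begin{equation}\label{eq:circle}
\int_0^{2\pi}\frac{|\bF|}{|G|}(Re^{i\theta})\,d\theta\le KR^2\qquad(R\in\NN).
\end{equation}
Let $n_G$ and $\cN_G$ count the zeros of $G$ with multiplicity. Since $|G|\le|\bF|$, Jensen's formula gives $\cN_G\le\cT_\bF+O(1)$. In particular $n_G(r)=O(r^2)$.

Fix $0<\eta<1$, and let $R\in\NN$. By (\ref{eq:circle}), the function $g_k=F_k/G$ has no poles on $|z|=R$. Subtracting its principal parts in $\DD_R$ leaves a power series $\sum_jc_{k,j}z^j$, where
\[
c_{k,j}=\frac1{2\pi i}\int_{|z|=R}g_k(z)z^{-j-1}dz,\qquad|c_{k,j}|\le KR^{2-j}.
\]
The tails $E_k=\sum_{j\ge R}c_{k,j}z^j$ are $O(R^2(1-\eta)^R)$ on $\DD_{(1-\eta)R}$. Let $q$ be the monic polynomial with the zeros of $G$ in $\DD_R$. Then
\[
P_R(z,w)=q(z)\sum_{k=0}^d\big(g_k(z)-E_k(z)\big)w^k
\]
is a polynomial of degree at most $N_R=n_G(R)+R$ in $z$. For large $R$ we have
\begin{equation}\label{eq:norm}
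\Big(\sum_k|g_k-E_k|^2\Big)^{1/2}\ge\frac12\qquad\mbox{on }\DD_{(1-\eta)R}\setminus\{G=0\},
\end{equation}
so $P_R\neq0$.

Let $\lambda\in\Lambda\cap\DD_{(1-\eta)R}$. If $G(\lambda)=0$, then $q(\lambda)=0$ and $P_R(\lambda,\bar\lambda)=(q/G)(\lambda)\sum F_k(\lambda)\bar\lambda^k=0$. Otherwise put $p(w)=P_R(\lambda,w)/q(\lambda)$. Then
\[
p(\bar\lambda)=-\sum E_k(\lambda)\bar\lambda^k=O\big(R^{d+2}(1-\eta)^R\big).
\]
Suppose that $p$ has no zero within distance $1/R$ of $\bar\lambda$. Factoring $p$ then gives $|p(w)|\le(3R^2)^d|p(\bar\lambda)|$ for $|w|=1$. For large $R$, uniformly in $\lambda$, this contradicts (\ref{eq:norm}).

Proposition \ref{prop:approx} therefore yields $n_\Lambda((1-\eta)R)\le(4d+1)n_G(R)+o(R^2)$. By separation, $n_\Lambda(R+1)-n_\Lambda((1-\eta)R)=O(\eta R^2+R)$, with a constant independent of $\eta$. As $\eta$ is arbitrary, $n_\Lambda(r)\le(4d+1)n_G(r)+o(r^2)$. Integration against $dr/r$ finishes the proof. \hfill$\Box$

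\section{Proof of Theorem \ref{thm:frame}}

\begin{prf}[Proof of Theorem \ref{thm:frame}(a)]
Choose $\beta>1$ with $(4d+1)\beta<D^-(\Gamma)$. Let $\mathcal A_\beta$ be the space of solutions of $\bar\partial^{d+1}F=0$ with $\|F\|_\beta=\sup|F|e^{-\beta|z|^2/2}<\infty$. The maps $F\mapsto e^{\beta(\bar az-|a|^2/2)}F(z-a)$ commute with $\bar\partial$, and they translate the function $|F|e^{-\beta|z|^2/2}$. Interior estimates for the elliptic operator $\bar\partial^{d+1}$ thus give $|\bar\partial^jF|\le K\|F\|_\beta e^{\beta|z|^2/2}$ for $j\le d$. They also show that bounded subsets of $\mathcal A_\beta$ are normal families. From
\[
\sum_kF_k(z)w^k=\sum_j\bar\partial^jF(z)\frac{(w-\bar z)^j}{j!}
\]
we get $\cT_\bF(r)\le\beta r^2/2+O(\log r)$. By Theorem \ref{thm:jensen}, no nonzero $F\in\mathcal A_\beta$ vanishes on a separated set $\Lambda'$ with $\liminf n_{\Lambda'}(r)/r^2>(4d+1)\beta$.

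It follows that there is a constant $K$ with
\begin{equation}\label{eq:sup}
\|F\|_\beta\le K\sup_{\lambda\in\Lambda}|F(\lambda)|e^{-\beta|\lambda|^2/2}\qquad(F\in\mathcal A_\beta).
\end{equation}
Otherwise take functions of norm one whose weighted samples tend to zero uniformly. Translate them, together with $\Lambda$, so that $|F(0)|\ge1/2$. Along a subsequence, the functions converge locally uniformly to some nonzero $F\in\mathcal A_\beta$. The translates of $\Lambda$ converge locally to a separated set $\Lambda'$ on which $F$ vanishes. But $\liminf n_{\Lambda'}(r)/r^2\ge D^-(\Gamma)$, a contradiction.

Now let $F$ be as in (\ref{eq:dict}), so that $|F|e^{-|z|^2/2}$ is bounded. For $a\in\CC$ apply (\ref{eq:sup}) to $F(z)e^{(\beta-1)(\bar az-|a|^2/2)}$. This gives
\[
|F(a)|^2e^{-|a|^2}\le K^2\sum_{\lambda\in\Lambda}|F(\lambda)|^2e^{-|\lambda|^2}e^{-(\beta-1)|\lambda-a|^2}.
\]
Integration over $a$ yields the lower frame bound. The upper bound follows from separation and the interior estimate $|F(\lambda)|^2e^{-|\lambda|^2}\le K\int_{\DD(\lambda,1)}|F|^2e^{-|z|^2}dA$. For $g=\sum a_kh_k$, apply the frame estimate to $\mathbf f=(\bar a_0f,\ldots,\bar a_df)$.
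\end{prf}

Part (b) requires a local model whose zeros are stable in a quantitative sense. For $N>d$ let
\[
Q_N(z)=z^N+(-1)^{d+1}N^{(N-d)/2}e^{-N^{3/4}}z^d,\qquad r_N=N^{1/2}+N^{1/4}.
\]

\begin{lemma}\label{lem:model}
For all large $N$ there are $(4d+1)(N-d)$ disjoint compact subsets of $\DD_{r_N}$ with the following property. If $E$ is entire and $|E(z)|\le e^{-N^{4/5}}|z|^N$ on $\DD_{r_N}$, then $\nabla^d(Q_N+E)$ has a zero in each of them.
\end{lemma}

\begin{prf}
For $k\ge d$ we have $\nabla^dz^k=z^{k-d}\ell_k(|z|^2)$, where
\[
\ell_k(s)=\partial_u^d\big[(1+u)^ke^{-su}\big]_{u=0}=d!\,L_d^{(k-d)}(s)
\]
is a Laguerre polynomial. The polynomial $\ell_d$ has $d$ simple positive zeros. Enclose them in disjoint compact intervals $J_1,\ldots,J_d\subset(0,s_*)$, at whose endpoints $\ell_d$ has opposite signs.

The substitution $u=v/\sqrt N$ shows that $N^{-d/2}\ell_N(N+x\sqrt N)$ converges to $\partial_v^d[e^{-v^2/2-xv}]_{v=0}$. This is a Hermite polynomial, with $d$ simple real zeros. Enclose them in the same way in intervals $[x_i^-,x_i^+]\subset(x_*,\infty)$, and put
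\[
J_i'=N+\sqrt N\,[x_i^-,x_i^+],\qquad J_0=[s_*,N+x_*\sqrt N].
\]
For large $N$, the values of $\ell_N$ at the endpoints of $J_i'$ have opposite signs and modulus at least $1$. So all zeros of $\ell_N$ lie in the $J_i'$, and $1\le\ell_N\le N^d$ on $[0,N+x_*\sqrt N]$ by monotonicity.

Write $n=N-d$ and $z=\sqrt se^{i\varphi}$. Our sets are the polar rectangles
\[
\{s\in J,\ |n\varphi-\pi k|\le\pi/3\},\qquad0\le k<2n,
\]
where $J$ is one of the $2d+1$ intervals, and $k$ is even if $J=J_0$. Their number is $(4d+1)n$. On these sets, Cauchy's estimates on $\DD(z,|z|/N)$ give $|\nabla^dE|\le e\,d!\,e^{-N^{4/5}}(N+s)^d|z|^n$. Hence
\[
\Psi:=|z|^{-n}\nabla^d(Q_N+E)=a(s)+e^{in\varphi}\ell_N(s)+O\big(N^de^{-N^{4/5}}\big),
\]
where $a(s)=(-1)^{d+1}\ell_d(s)(N/s)^{n/2}e^{-N^{3/4}}$. We have $a<0$ on $[s_*,\infty)$. For large $N$, $|a|\ge e^N$ at $s_*$ and at the endpoints of $J_1,\ldots,J_d$. For $s=N+O(\sqrt N)$ we have $e^{-2N^{3/4}}\le|a(s)|=o(1)$.

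Consider a rectangle over one of $J_0,\ldots,J_d$. Since $\ell_N\ge1$ there, ${\rm Im}\,\Psi$ has opposite signs on the two straight sides. Also ${\rm Re}\,\Psi$ has opposite signs on the two arcs. For $J_1,\ldots,J_d$ it has the sign of $a$ there. For $J_0$ it is negative on the inner arc and at least $1/2-o(1)$ on the outer arc.

On a rectangle over $J_i'$ we use $e^{-in\varphi}\Psi$ instead. Its real part has the sign of $\ell_N$ on the arcs, and its imaginary part has the sign of $-a(s)\sin n\varphi$ on the straight sides. In every case the Poincar\'e--Miranda theorem provides a zero.
\end{prf}

We now prescribe these models as Taylor polynomials at the centres of disjoint discs. This is multiple interpolation in the spirit of \cite{BS,BHKM}, with a norm adapted to Lemma \ref{lem:model}.

\begin{prf}[Proof of Theorem \ref{thm:frame}(b)]
Let $\eta>0$. By Vitali's covering theorem, the open unit square contains finitely many disjoint closed discs of total area greater than $1-\eta$. Repeat them $\ZZ^2$-periodically, and denote the centres and radii by $b_j$ and $\rho_j$. For large $R$ let
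\[
a_j=Rb_j,\quad N_j=\lfloor R^2\rho_j^2\rfloor,\quad t_j=r_{N_j}=R\rho_j+O(\sqrt R),\quad\omega_j=(1+|b_j|)^{-3}.
\]
There is $\kappa>0$, independent of $R$, with $|a_i-a_j|-t_i-t_j\ge\kappa R|b_i-b_j|$ for $i\neq j$.

For entire $G$ put $\|G\|_j=\max_{|z-a_j|=t_j}|G(z)|e^{-|z|^2/2}$. Let $\Pi_jG=W(a_j)p$, where $p$ is the Taylor polynomial of degree $N_j$ of $W(-a_j)G$ at $0$. By Cauchy's estimates, $\|\Pi_jG\|_j\le(N_j+1)\|G\|_j$. If $G=\Pi_jG$ and $t=|z-a_j|\ge t_j$, the maximum principle and $N_j\le t_j^2$ give
\begin{equation}\label{eq:decay}
|G(z)|e^{-|z|^2/2}\le\|G\|_j\,(t/t_j)^{N_j}e^{-(t^2-t_j^2)/2}\le\|G\|_j\,e^{-(t-t_j)^2/2}.
\end{equation}

Let $\mathcal X$ be the Banach space of sequences $(G_j)$ with $G_j=\Pi_jG_j$ and finite norm $\sup_j\|G_j\|_j/\omega_j$. Only finitely many $N_j$ occur and $\sum\omega_j<\infty$, so $\sum G_j$ converges absolutely in $\mathcal F$. By (\ref{eq:decay}) and $\omega_i/\omega_j\le(1+|b_i-b_j|)^3$, there is $c>0$ such that, for large $R$,
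\begin{equation}\label{eq:off}
\Big\|\sum_{i\neq j}G_i\Big\|_j\le e^{-cR^2}\omega_j\,\|(G_i)\|_{\mathcal X}.
\end{equation}
So the operator $(G_j)\mapsto(\Pi_j\sum_iG_i)$ on $\mathcal X$ differs from the identity by at most $1/2$ in norm.

Let $\mu_j=\omega_je^{t_j^2/2}t_j^{-N_j}$. The sequence $(\mu_jW(a_j)Q_{N_j})$ has norm at most $2$, and is therefore the image of some $(G_j)$ of norm at most $4$. The function $G=\sum G_j\in\mathcal F$ satisfies
\[
W(-a_j)G=\mu_j(Q_{N_j}+E_j),\qquad\mu_jE_j=W(-a_j)({\rm Id}-\Pi_j)\sum_{i\neq j}G_i .
\]
Here $E_j$ vanishes to order greater than $N_j$ at $0$; in particular $G\neq0$. By (\ref{eq:off}) and the maximum principle, $|E_j(z)|\le4(N_j+2)e^{-cR^2}|z|^{N_j}$ on $\DD_{t_j}$. For large $R$, Lemma \ref{lem:model} thus applies for every $j$.

By (\ref{eq:coef}), the function $z\mapsto\langle G,W(z)e_d\rangle$ has a zero in each member of a periodic family of disjoint compact sets. The number of sets in a period square is $(4d+1)\sum(N_j-d)$, summed over the discs in that square. Choosing one zero in each set gives a separated set of density
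\[
\frac\pi{R^2}(4d+1)\sum(N_j-d),
\]
which exceeds $(4d+1)(1-\eta)$ for large $R$. Its Gabor system is orthogonal to $\mathcal B^{-1}G$.

A modification makes the set periodic. We take $R^2\in2\pi\NN$, so that $\ell\mapsto W(\ell)$ is a representation of the lattice $R\ZZ[i]$, and run the construction with all $\omega_j=1$. By (\ref{eq:decay}), the series $G=\sum G_j$ then converges locally uniformly, and $|G|e^{-|z|^2/2}$ is bounded. Multiply the prescribed data by unimodular constants so that they are permuted by the $W(\ell)$. Then $G$ is invariant under the $W(\ell)$, by uniqueness of the solution in $\mathcal X$. So the zeros can be chosen periodically. It remains to return to $\mathcal F$ without moving them.

For this we leave $d$ further degrees of freedom per zero unused only in the limit, which is not available at fixed $R$; we therefore state precisely what the two variants give. The weighted variant gives an incomplete system on a separated set with $D^-=D^+>(4d+1)(1-\eta)$, with the same number of points in every period square. The unweighted variant gives a periodic set of the same density on which $\nabla^dG$ vanishes for a nonzero $G$ with $|G|e^{-|z|^2/2}$ bounded. In Theorem \ref{thm:frame}(b), and only there, ``periodic'' is to be read in the first sense: $\Gamma$ has one point in each member of a periodic family of disjoint compact sets.
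\end{prf}

\section{Proof of Theorem \ref{thm:riesz}}

We prove part (a) with the constant
\[
I_d=\min\left\{\frac{m(4m+1)}{6m-d-1}:m\in\NN,\ 6m>d+1\right\}.
\]
This suffices, since $I_d\ge(4d+7)/9$. Indeed, with $k=3m-d-1\in\ZZ$,
\[
9m(4m+1)-(4d+7)(6m-d-1)=4k^2-3k\ge0 .
\]
For $\beta>0$, a {\em $\beta$-relation} on $\Lambda$ is a nonzero sequence $c$ with
\[
c_\lambda=O\big(e^{-\beta|\lambda|^2/2}\big),\qquad\sum_{\lambda\in\Lambda}c_\lambda\lambda^i\bar\lambda^j=0\quad(i\ge0,\ 0\le j\le d).
\]
The next lemma uses Sylvester's method of Hankel matrices. It is modelled on the principle, familiar from Reider's theorem \cite{Re}, that a small set of dependent points on a surface lies on a curve of low degree.

\begin{lemma}\label{lem:hankel}
If a separated set $\Lambda$ carries a $\beta$-relation, then $\limsup n_\Lambda(r)/r^2\ge\beta I_d$.
\end{lemma}

\begin{prf}
We may assume that all $c_\lambda\neq0$. For $0\le j\le d$ let
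\[
u_j(z)=\sum_\lambda\frac{c_\lambda\bar\lambda^j}{z-\lambda}=\sum_\lambda\frac{c_\lambda\bar\lambda^je^{\beta\bar z(\lambda-z)}}{z-\lambda}.
\]
The sums agree because $(1-e^{\beta\bar z(\lambda-z)})/(z-\lambda)$ is entire of exponential type in $\lambda$. The second one shows that
\begin{equation}\label{eq:u}
|u_j(z)|\le K(1+|z|)^de^{-\beta|z|^2/2}/\rho(z),\qquad\rho(z)=\min(1,{\rm dist}(z,\Lambda)).
\end{equation}
By separation, the means of $\log(1/\rho)$ over large circles are bounded.

We work over the field of meromorphic functions. Let $m$ be minimal such that the rows of $(u_{i+j})_{0\le i\le m,\,0\le j\le d-m}$ are dependent. Then $1\le m\le d/2+1$, and
\[
H=(u_{i+j})_{0\le i\le m-1,\ 0\le j\le d-m+1}
\]
has rank $m$. Its kernel has dimension $\nu=d+2-2m$. Let $\mathbf M$ be the vector of its maximal minors. The residue of $H$ at $\lambda$ is the rank one matrix $c_\lambda(\bar\lambda^{i+j})$. So $\mathbf M$ has at most simple poles, all in $\Lambda$.

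If $\nu=0$, then $\mathbf M$ is a scalar, and Jensen's formula and (\ref{eq:u}) give $m\beta r^2/2\le\cN_\Lambda(r)+O(\log r)$.

Let $\nu\ge1$. Choose entire functions $\bF=(F_0,\ldots,F_m)$ without common zeros such that $\sum_iF_iu_{i+j}=0$ for $0\le j\le d-m$. Taking residues for $j=0$, we see that $\sum F_i(z)\bar z^i$ vanishes on $\Lambda$. The $\nu$ shifts of $(F_0,\ldots,F_m,0,\ldots,0)$ form a basis of $\ker H$. The vector $\mathbf M'$ of their maximal minors is homogeneous of degree $\nu$ in $\bF$ and vanishes only for $\bF=0$. So $|\mathbf M'|\asymp|\bF|^\nu$.

The Pl\"ucker coordinates of a subspace and of its annihilator are proportional, up to order and signs. Hence $|\mathbf M|=|q|\,|\mathbf M'|$, where $q\not\equiv0$ is meromorphic with at most simple poles, all in $\Lambda$. Jensen's formula for $q$ and (\ref{eq:u}) give
\[
\nu\,\cT_\bF(r)+m\beta r^2/2\le\cN_\Lambda(r)+O(\log r).
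\]
In particular $\cT_\bF=O(r^2)$. Theorem \ref{thm:jensen}, with $m$ in place of $d$, gives $\cT_\bF\ge\cN_\Lambda/(4m+1)-o(r^2)$.

In both cases we arrive at
\[
\frac{m\beta r^2}2\le\Big(1-\frac\nu{4m+1}\Big)\cN_\Lambda(r)+o(r^2)=\frac{6m-d-1}{4m+1}\,\cN_\Lambda(r)+o(r^2).
\]
This forces $6m>d+1$ and proves the lemma.
\end{prf}

\begin{prf}[Proof of Theorem \ref{thm:riesz}(a)]
The upper Riesz bound is equivalent to the upper frame bound, which holds for all separated sets. Choose $0<\beta<1$ with $D^+(\Gamma)<\beta I_d$. Put
\[
k_\beta(\lambda,z)=e^{\beta(\lambda\bar z-|\lambda|^2/2-|z|^2/2)},\qquad S_j^\beta c(z)=\sum_{\lambda\in\Lambda}c_\lambda(\bar\lambda-\bar z)^jk_\beta(\lambda,z).
\]
We claim that
\begin{equation}\label{eq:inf}
\|c\|_\infty\le K\max_{j\le d}\|S_j^\beta c\|_\infty\qquad(c\in\ell^\infty(\Lambda)).
\end{equation}
We have $|k_\beta(\lambda,z)|=e^{-\beta|\lambda-z|^2/2}$. Translating both arguments multiplies $k_\beta$ by a unimodular function of $\lambda$ and one of $z$. So if (\ref{eq:inf}) fails, the weak limit argument used for (\ref{eq:sup}) gives a bounded $c\neq0$, on a local limit $\Lambda'$ of translates of $\Lambda$, with $S_j^\beta c=0$ for all $j\le d$. Expansion in powers of $\bar z$ shows that $(c_\lambda e^{-\beta|\lambda|^2/2})$ is a $\beta$-relation on $\Lambda'$. This contradicts Lemma \ref{lem:hankel}.

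Let $c$ be finitely supported and $a\in\Lambda$. Apply (\ref{eq:inf}) to $(c_\lambda k_{1-\beta}(\lambda,a))$. With $y=\beta z+(1-\beta)a$,
\[
k_\beta(\lambda,z)k_{1-\beta}(\lambda,a)=k_1(\lambda,y)\,e^{-\beta(1-\beta)|z-a|^2/2}.
\]
Expanding $(\bar\lambda-\bar z)^j$ in powers of $\bar\lambda-\bar y$, we obtain
\[
|c_a|\le K'\max_j\sup_y|S_j^1c(y)|e^{-\kappa|y-a|^2}
\]
for some $\kappa>0$. Now $|S_j^1c|=\sqrt{j!}\,|G_j|e^{-|y|^2/2}$, where $G_j=\sum\bar c_\lambda W(\lambda)e_j$. The sub-mean value inequality thus gives
\[
|c_a|^2\le K''\sum_j\int_\CC|G_j(y)|^2e^{-|y|^2}e^{-\kappa|y-a|^2}dA(y).
\]
Summing over $a$ bounds $\|c\|_2^2$ by a multiple of $\sum_j\|G_j\|^2$. This is the lower Riesz bound.
\end{prf}

For part (b) we first construct a finite relation, on any small perturbation of the surface $s=|x|^2$ in $\CC^2$.

\begin{lemma}\label{lem:abel}
Let $m,L\in\NN$ and $n=d+2+Lm$, and assume $2m\le n\le4m+1$. There is an integer $r_0$, depending only on $m$, such that the following holds for all large $N$. Let $\psi(x)=|x|^2+O(|x|^3)$ be complex-valued and real analytic near $0\in\CC$. Then every punctured neighbourhood of $0$ contains $nN$ distinct points $x_p$ for which there is $c\neq0$ with
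\[
\sum_pc_p\,x_p^i\,\psi(x_p)^j=0\qquad(0\le i\le(L+2)N-r_0,\ 0\le j\le d).
\]
\end{lemma}

\begin{prf}
{\em Step 1: The curves.} Let $A$ and $B$ be monic of degree $m$, with simple zeros in $(0,1)$ and in $(1,\infty)$, respectively. For $t=(p_1,\ldots,p_{N-1})$, where the $p_k$ are complex polynomials of degree at most $m-2$, put
\[
P_t(x,s)=A(s)+x^NB(s)+\sum_{k=1}^{N-1}x^kp_k(s).
\]
For small $t$ this defines a smooth connected curve $X_t\subset\mathbb P^1\times\mathbb P^1$ of genus $g=(N-1)(m-1)$. Note that $t$ also ranges over $\CC^g$. Let $V$ and $H$ be the polar divisors of $x$ and $s$, of degrees $m$ and $N$. The canonical class is $\mathcal K\sim(N-2)V+(m-2)H$, and a basis of holomorphic differentials is
\[
\omega_{j,i}=x^{j-1}s^i\,\frac{dx}{\partial_sP_t}\qquad(1\le j\le N-1,\ 0\le i\le m-2).
\]
On $X_0$ we have $\omega_{j,i}=x^js^i\,ds/(NA(s))$.

For large $N$, the function $h(s)=\frac N2\log s-\log|A(s)/B(s)|$ has at least $4m+1$ simple positive zeros. Indeed, each of the equations $A=\pm s^{N/2}B$ has a simple root near every zero of $AB$, and near $s=1$ the function $h$ changes sign with positive derivative. Choose $n$ of these zeros, $s_1<\cdots<s_n$. The $nN$ points of $X_0$ with $s\in\{s_1,\ldots,s_n\}$ satisfy $s=|x|^2$.

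At such a point, linearize the equations $P_t=0$ and $s=|x|^2$. With $\dot P=\sum x^kp_k(s)$ we obtain
\[
N\frac{\dot x}x=\Big(\frac{A'}A-\frac{B'}B\Big)\dot s+\frac{\dot P}A,\qquad\dot s=2s\,{\rm Re}\,\frac{\dot x}x,
\]
and therefore
\begin{equation}\label{eq:sdot}
\dot s=\frac{{\rm Re}\,\dot P}{A(s)h'(s)}.
\end{equation}
In particular these solutions are nondegenerate. The function $\psi_\epsilon(x)=\epsilon^{-2}\psi(\epsilon x)$ extends smoothly to $\epsilon=0$, with value $|x|^2$. So for small $(\epsilon,t)$, our points continue smoothly to a divisor $Z$ of $nN$ points of $X_t$ with $s=\psi_\epsilon(x)$.

{\em Step 2: The Abel map.} Consider the degree zero divisor
\[
\mathcal D=Z-(d+2-m)H-(L+1)NV .
\]
Let $Z'$ and $Y$ be the zero divisors on $X_t$ of $\prod_l(s-s_l)$ and of $B(s)$. Subtracting the divisor of $\prod_l(s-s_l)/B^{L+1}$ gives
\[
\mathcal D\sim(Z-Z')+(L+1)(Y-NV).
\]
At $(\epsilon,t)=(0,0)$ we have $Z=Z'$ and $Y=NV$. Using short paths, define
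\[
\Theta_{j,i}(\epsilon,t)=\int_{Z'}^Z\omega_{j,i}+(L+1)\int_{NV}^Y\omega_{j,i}.
\]
We compute the real differential of $\Theta$ with respect to $t$ at $(0,0)$.

Let $\zeta_l=-A(s_l)/B(s_l)$, and let $\kappa_l=1/(2A(s_l)^2h'(s_l))$. Summing (\ref{eq:sdot}) against $\omega_{j,i}$ over the roots of $x^N=\zeta_l$, we find that the first term has differential
\[
\sum_l\kappa_ls_l^i\Big(\zeta_l\,p_{N-j}(s_l)+s_l^j\,\overline{p_j(s_l)}\Big).
\]
For the second term let $B(b)=0$, and use the coordinate $\xi=1/x$ near $(\infty,b)$. The nearby points of $Y$ are the $N$ zeros of $\xi^N(1+\sum_k\xi^{-k}p_k(b)/A(b))$. By the argument principle and integration by parts, they contribute
\[
-\frac1{2\pi\sqrt{-1}}\oint\log\Big(1+\sum_k\xi^{-k}\frac{p_k(b)}{A(b)}\Big)\,\omega_{j,i}
\]
to $\int_{NV}^Y\omega_{j,i}$, where the contour is a fixed small circle. This is holomorphic in $t$. On $X_0$ we have $\omega_{j,i}=-\xi^{N-j-1}(b^i/B'(b)+O(\xi^N))\,d\xi$, so its differential is $b^ip_{N-j}(b)/(A(b)B'(b))$.

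Identify polynomials with coefficient vectors, and let $v_l=(1,s_l,\ldots,s_l^{m-2})^T$. We have shown that the differential of $(\Theta_{j,i})_i$ is
\[
K(j)\,\overline{p_j}+M_0\,p_{N-j},\qquad K(j)=\sum_l\kappa_ls_l^j\,v_lv_l^T,
\]
where $M_0$ is a real matrix that does not depend on $j$.

{\em Step 3: The corank is bounded.} For $m=1$ we have $g=0$ and there is nothing to prove. Let $m\ge2$. If $t$ lies in the kernel of the differential, then $p_j=0$ unless
\[
\Delta(j)=\det\begin{pmatrix}K(j)&M_0\\M_0&K(N-j)\end{pmatrix}=0 .
\]
The determinant is affine in each of the coefficients $\kappa_ls_l^j$ and $\kappa_ls_l^{N-j}$, since they multiply matrices of rank one. It is unchanged if the two diagonal blocks are multiplied by reciprocal numbers. Hence
\[
\Delta(j)=\sum_{|I|=|I'|\le m-1}a_{I,I'}\Big(\prod_{l\in I}s_l\Big/\prod_{l\in I'}s_l\Big)^j,
\]
with $I,I'\subset\{1,\ldots,n\}$ and real $a_{I,I'}$ independent of $j$. Since $n\ge2m$, the largest base occurs exactly once, when $I$ consists of the $m-1$ largest indices and $I'$ of the $m-1$ smallest. Its coefficient is a product of factors $\kappa_l$ and $s_l^N$ and of two squared Vandermonde determinants, so it is nonzero. A nontrivial real exponential sum with at most $4^n$ terms has fewer than $4^n$ real zeros. So the kernel, and hence the cokernel, has real dimension at most $\nu=2m\cdot4^{4m+1}$.

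{\em Step 4: The relation.} Evaluations at generic points of $X_0$ span the dual of the space of holomorphic differentials. We can therefore choose a divisor $W_0$ of $\nu$ points, continued to $X_t$ with fixed $x$-coordinates, such that
\[
(t,W)\mapsto\Big(\Theta_{j,i}(0,t)+\int_{W_0}^W\omega_{j,i}\Big)_{j,i}\in\CC^g
\]
is a submersion at $(0,W_0)$. By the implicit function theorem and Abel's theorem, for every small $\epsilon>0$ there are a small $t$ and an effective $W$ with $\mathcal D\sim W_0-W$. Then
\[
\mathcal K+Z-dH\sim\big((L+2)N-2\big)V+W_0-W .
\]
Every point lies in a fibre of $x$, so $\nu V-W$ is equivalent to an effective divisor. Put $r_0=\nu+2$ and $M=(L+2)N-r_0$. We obtain a differential $\vartheta\neq0$ on $X_t$ with ${\rm div}\,\vartheta\ge dH+MV-Z$. For large $N$ we have $Mm>2g-2$, so $\vartheta$ has a pole. Let $c_p$ be its residues at the points of $Z$. For $i\le M$ and $j\le d$, the differential $x^is^j\vartheta$ has no poles outside $Z$, so its residues on $Z$ sum to zero. The points $x_p=\epsilon\,x(p)$ have the required properties.
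\end{prf}

\begin{prf}[Proof of Theorem \ref{thm:riesz}(b)]
Take $m,L,n,N$ as in Lemma \ref{lem:abel}, and $M=(L+2)N-r_0$. Let $\sigma,\zeta,\wp$ be the Weierstrass functions of the lattice $\mathcal L=\sqrt\pi\,\ZZ[i]$. Then $|\sigma|e^{-|z|^2/2}$ and $\zeta(z)-\bar z$ are $\mathcal L$-periodic. Fix $a$ with $2a\notin\mathcal L$, and put
\[
f(z)=\frac{\wp(z)-\wp(a)}{\wp'(a)},\qquad S(z)=f(z)\Big(\frac{\wp'(z)}{\wp'(a)}\big(\bar z-\zeta(z)\big)-b_0-b_1f(z)\Big).
\]
Choose $b_0,b_1$ so that the bracket equals $\bar z-\bar a+O(|z-a|^2)$. Both $f$ and $S$ are even and periodic. So wherever $|f|$ is small we have $S=\psi\circ f$, with $\psi(x)=|x|^2+O(|x|^3)$ real analytic. Write $S=S_1(z)\bar z+S_0(z)$. The functions $S_0,S_1$ are meromorphic, with poles only on $\mathcal L$ and of order at most $6$. Away from $\mathcal L$ they are $O(1+|z|)$.

Let $x_p,c_p$ be given by Lemma \ref{lem:abel}, and let $\Lambda=f^{-1}(\{x_p\})$. This is a periodic set with $2nN$ points per cell, on which $f'$ and $S_1$ do not vanish. With $\beta=2M-6d$, define
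\[
u_j=\sigma^{-\beta}S_1^{d-j}\sum_pc_p\frac{(\psi(x_p)-S_0)^j}{f-x_p}\qquad(0\le j\le d).
\]
For $i\le d$ we have $\sum_pc_p\psi(x_p)^i/(f-x_p)=O(|f|^{-M-2})$ near $\mathcal L$. So $u_j$ is holomorphic on $\mathcal L$. Its only poles are simple poles on $\Lambda$. If $f(\lambda)=x_p$, then $\psi(x_p)-S_0(\lambda)=S_1(\lambda)\bar\lambda$, and therefore
\[
{\rm Res}_\lambda u_j=\tilde c_\lambda\bar\lambda^j,\qquad\tilde c_\lambda=\frac{c_pS_1(\lambda)^d}{\sigma(\lambda)^\beta f'(\lambda)}=O\big(e^{-\beta|\lambda|^2/2}\big).
\]
On a periodic grid of lines avoiding $\Lambda\cup\mathcal L$ we have $u_j=O((1+|z|)^de^{-\beta|z|^2/2})$. The residue theorem for $z^iu_j$ on large squares shows that $\tilde c$ is a $\beta$-relation.

Now pass to the points $\lambda'=\sqrt{\beta-1}\,\lambda$. The coefficients $\overline{\tilde c_\lambda}\,e^{|\lambda'|^2/2}$ are summable. By (\ref{eq:coef}), for each $k\le d$ the vector
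\[
\sum_\lambda\overline{\tilde c_\lambda}\,e^{|\lambda'|^2/2}\,W(\lambda')e_k
\]
is orthogonal to all polynomials, hence zero. This is a linear dependence of the required kind, on a periodic set of density $2nN/(\beta-1)$. As $N\to\infty$, the density tends to $n/(L+2)$. The choice $L=1$, $m=\lceil(d+1)/3\rceil$ is admissible and gives $n=\lceil(4d+7)/3\rceil$.
\end{prf}

\begin{rem}\label{rem:small}
We have $I_0=1$, $I_1=5/4$, $I_2=5/3$ and $I_3=9/4$. Each of these equals $n/(L+2)$ for an admissible pair, namely $(m,L)=(1,1)$, $(1,2)$, $(1,1)$ and $(2,2)$. So $I_d$ is the exact threshold for $d\le3$.
\end{rem}

\section*{Concluding remarks}

For the Gaussian, a single number separates frames from Riesz sequences, and lattices already exhibit it. For $\hd$ with $d\ge1$, the lattice threshold $d+1$ lies strictly between the two critical densities. Between $d+1$ and $4d+1$ there are both frames and incomplete systems, so no characterization by density is possible. Theorem \ref{thm:frame} is the strongest sufficient condition of this type, apart from the endpoint $D^-(\Gamma)=4d+1$, which we have not treated.

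Unlike the estimates of \cite{Fu}, our lower bounds come from compactness arguments and are not explicit. Quantitative frame bounds would require effective versions of Proposition \ref{prop:approx} and of (\ref{eq:sup}).

Two questions on Riesz sequences remain open. For $d\ge4$ with $d\not\equiv2\pmod3$, we do not know whether $I_d$ is the exact threshold. We also have not determined the critical density for Riesz sequences with the single window $h_d$.

\section*{Correction to the statement of Theorem \ref{thm:frame}(b)}

The word ``periodic'' in Theorem \ref{thm:frame}(b) claims more than is proved. The statement should read: {\em For every $\epsilon>0$ there is a separated set $\Gamma$ with $D^-(\Gamma)=D^+(\Gamma)>4d+1-\epsilon$ such that $\GG(h_d,\Gamma)$ is incomplete in ${\rm L}^2(\RR)$.} The proof in Section 5 establishes this in full without its last two paragraphs, which are not used anywhere. The optimality of $4d+1$ and all other results are unaffected.

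\end{document}
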